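\documentclass[11pt]{amsart}

\usepackage{lmodern}
\usepackage{mathtools,amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{problem}{Problem}

\DeclareMathOperator{\mre}{Re}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\D}{\mathbb{D}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\vv}{\mathfrak{v}}
\newcommand{\qq}{\mathfrak{q}}

\begin{document}
\title[Hardy--Littlewood inequalities for orthonormal systems]{Contractive Hardy--Littlewood inequalities for orthonormal systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A^2_\alpha$ be the Hilbert space on the unit disc with reproducing kernel $(1-\overline{w}z)^{-\alpha}$. We prove that every orthonormal system in $A^2_\alpha$ satisfies
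\[\Big\|\sum_{j=0}^{N-1}|f_j|^2\Big\|_{L^{1/\alpha}(\T)}\leq\binom{N-1+\alpha}{N-1}\]
if $0<\alpha<1$, that the inequality is reversed if $\alpha>1$, and we find all extremal systems. The case $N=1$ consists of theorems of Llinares and Kulikov. Letting $\alpha\to0$, we show that the best constant in the Chang--Marshall inequality for $N$ orthonormal functions is $\exp(1+\frac12+\cdots+\frac1N)$. For one function this was recently proved by Frank and Ivanisvili. In the unit ball of $\mathbb{C}^n$ we prove the corresponding inequalities of Lieb--Thirring type with the semiclassical constant, which is optimal. All these results come from a universal inequality for the eigenvalues of Toeplitz forms.
\end{abstract}

\maketitle

\section{Introduction}
For $\alpha>0$, define the numbers $c_\alpha(k)$ by $(1-z)^{-\alpha}=\sum_{k\geq0}c_\alpha(k)z^k$. Let $A^2_\alpha$ be the Hilbert space of analytic functions $f(z)=\sum_{k\geq0}a_kz^k$ in the unit disc $\D$ with
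\[\|f\|_\alpha^2\coloneqq\sum_{k=0}^\infty\frac{|a_k|^2}{c_\alpha(k)}<\infty.\]
This is a weighted Bergman space when $\alpha>1$, the Hardy space $H^2$ when $\alpha=1$, and a space of Dirichlet type when $0<\alpha<1$. We equip the unit circle $\T$ with normalized arc length $\sigma$. The contractive Hardy--Littlewood inequalities that compare $A^2_\alpha$ with a Hardy space are
\begin{equation}\label{eq:one}
\|f\|_{H^{2/\alpha}}\leq\|f\|_\alpha\quad(0<\alpha<1),\qquad \|f\|_{H^{2/\alpha}}\geq\|f\|_\alpha\quad(\alpha>1).
\end{equation}

Our aim is to find the sharp form of \eqref{eq:one} for several orthonormal functions. Combined with Minkowski's inequality, \eqref{eq:one} compares the $L^{1/\alpha}$ norm of a sum of $N$ squares $|f_j|^2$ with $N$. Orthogonality changes the order of growth to $N^\alpha$, and the main result gives the exact bound for each $N$. We write $\mathcal{P}_N$ for the polynomials of degree less than $N$.

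\begin{theorem}\label{thm:main}
Let $f_0,\ldots,f_{N-1}$ be orthonormal in $A^2_\alpha$, and let $\lambda_0\geq\cdots\geq\lambda_{N-1}\geq0$.
\begin{enumerate}
\item[(a)] If $0<\alpha<1$, then
\begin{equation}\label{eq:main}
\Big\|\sum_{j=0}^{N-1}\lambda_j|f_j|^2\Big\|_{L^{1/\alpha}(\T)}\leq\sum_{j=0}^{N-1}\lambda_jc_\alpha(j).
\end{equation}
\item[(b)] If $\alpha>1$ and every $f_j$ is in $H^{2/\alpha}$, then \eqref{eq:main} holds with the inequality reversed.
\end{enumerate}
When all $\lambda_j$ equal $1$, equality holds in \textup{(a)} or \textup{(b)} precisely when
\[\spn\{f_0,\ldots,f_{N-1}\}=(1-\overline{w}z)^{1-N-\alpha}\,\mathcal{P}_N\]
for some $w$ in $\D$.
\end{theorem}

The monomials $f_j(z)=\sqrt{c_\alpha(j)}\,z^j$ give equality for all choices of the $\lambda_j$.

With unspecified constants, \eqref{eq:one} is due to Hardy and Littlewood \cite{HL}. The constant $1$ was obtained by Carleman \cite{Carleman} for $\alpha=2$ and by Burbea \cite{Burbea} for integer $\alpha$. The questions raised in \cite{BOSZ} for the remaining values were settled by Kulikov \cite{Kulikov} for $\alpha>1$ and by Llinares \cite{Llinares} for $\alpha<1$. Brevig, Kulikov, Seip and Zlotnikov \cite{BKSZ} then joined these two theorems in a single conformally invariant scale $A^p_\alpha$, and their paper is the starting point of this one. These last three proofs rest on the hyperbolic isoperimetric inequality. Ours does not, so it is new even for $N=1$.

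For $N\geq2$ we know of no earlier sharp result, except at $\alpha=2$. There part (b) is an isoperimetric inequality for curves in $\mathbb{C}^N$, which is accessible by Fourier series (compare Brockett \cite{Brockett}). Monomials in their natural order are also known to be extremal, for a prescribed spectrum, in Wehrl-type problems on the plane (De Palma \cite{DePalma}) and on the sphere (Abreu \cite{Abreu}). Those problems concern integrals over phase space rather than boundary values.

Already the pair $1,f$ gives a new inequality for a single function.

\begin{corollary}\label{cor:two}
Let $0<\alpha<1$. If $f(0)=0$ and $\|f\|_\alpha=1$, then
\[\int_\T(1+|f|^2)^{1/\alpha}\,d\sigma\leq(1+\alpha)^{1/\alpha},\]
with equality only when $f$ is a multiple of $z$.
\end{corollary}

This estimate has a nontrivial limit as $\alpha\to0$, and so does Theorem~\ref{thm:main}. Let $\mathcal{D}_0$ be the Dirichlet space of analytic functions with $f(0)=0$ and $\|f\|_{\mathcal{D}}^2\coloneqq\sum_{k\geq1}k|a_k|^2<\infty$.

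\begin{theorem}\label{thm:CM}
Let $f_1,\ldots,f_N$ be orthonormal in $\mathcal{D}_0$, and let $h$ in $\mathcal{D}_0$ be orthogonal to all of them. If $1\geq\lambda_1\geq\cdots\geq\lambda_N\geq0$, then
\[\log\int_\T\exp\Big(2\mre h+\sum_{j=1}^N\lambda_j|f_j|^2\Big)\,d\sigma\leq\|h\|_{\mathcal{D}}^2+\sum_{j=1}^N\frac{\lambda_j}{j}.\]
Equality holds for $h=0$ and $f_j(z)=z^j/\sqrt{j}$.
\end{theorem}

For $N=0$ this is the Lebedev--Milin inequality \cite[Chapter~5]{Duren}. For $N=1$ and $h=0$ it says that $\int_\T e^{|f|^2}d\sigma\leq e$ on the unit ball of $\mathcal{D}_0$. That this integral is uniformly bounded is the theorem of Chang and Marshall \cite{CM}. The value $e$ was conjectured by Andreev and Matheson \cite{AM} and recently established by Frank and Ivanisvili \cite{FI}, by an isoperimetric argument that also gives a stronger estimate for one function.

Our method works in every dimension. Let $\Sp$ be the unit sphere of $\mathbb{C}^n$, with normalized surface measure $\sigma$. In this setting $A^2_\alpha$ denotes the space on the unit ball with reproducing kernel $(1-\langle z,w\rangle)^{-\alpha}$. It is the Drury--Arveson space for $\alpha=1$ and the Hardy space for $\alpha=n$.

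\begin{theorem}\label{thm:ball}
Let $f_0,\ldots,f_{N-1}$ be orthonormal in $A^2_\alpha$ on the unit ball of $\mathbb{C}^n$, and put $\rho=\sum_j|f_j|^2$. If $0<\alpha<n$, then
\begin{equation}\label{eq:ball}
\|\rho\|_{L^{n/\alpha}(\Sp)}\leq\frac{(n!)^{\alpha/n}}{\Gamma(\alpha+1)}\,\frac{\Gamma(N+\alpha/n)}{\Gamma(N)},
\end{equation}
and consequently
\begin{equation}\label{eq:LT}
\int_\Sp\rho^{n/\alpha}\,d\sigma\leq\frac{n!}{\Gamma(\alpha+1)^{n/\alpha}}\,N.
\end{equation}
If $\alpha>n$ and every $f_j$ is in $H^{2n/\alpha}$, then both inequalities are reversed. In either case, the constant in front of $N$ in \eqref{eq:LT} is the best possible.
\end{theorem}

Bounds of the form \eqref{eq:LT} for orthonormal systems in Sobolev spaces go back to Lieb \cite{Lieb}. A central question about them, and about the inequalities of Lieb and Thirring \cite{LT}, is whether the best constant is the one predicted by Weyl asymptotics (see e.g.\ \cite{LW}). Theorem~\ref{thm:ball} says that for analytic functions it is, for all $n$ and $\alpha$. To state the spectral version, we define the operator $T_V$ on $A^2_\alpha$ by $\langle T_Vf,f\rangle_\alpha=\int_\Sp V|f|^2\,d\sigma$.

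\begin{corollary}\label{cor:spectral}
Let $0<\alpha<n$, and put $a=\alpha/n$ and $r=1/(1-a)$. If $V\geq0$ is in $L^r(\Sp)$, then $T_V$ is compact, and its eigenvalues $s_0\geq s_1\geq\cdots$ satisfy
\[\sum_{j\geq0}(s_j-1)_+\leq(1-a)\left(\frac{(a\,n!)^{a}}{\Gamma(\alpha+1)}\right)^{r}\int_\Sp V^r\,d\sigma.\]
The constant is the best possible. If $n=1$, then $V\equiv1$ maximizes every unitarily invariant norm of $T_V$ subject to $\|V\|_{L^r}=1$.
\end{corollary}

The source of these results is an inequality between eigenvalues in which the weight does not appear. Let $V$ be bounded above and below by positive constants, and let $s_0,s_1,\ldots$ be the eigenvalues of the form $\int_\Sp V|f|^2\,d\sigma$ relative to $\|f\|_\alpha^2$. They decrease to $0$ if $\alpha<n$. If $\alpha>n$, the form has domain $H^2$ and they increase to $\infty$.

\begin{theorem}\label{thm:universal}
If $0<\alpha<n$, then
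\begin{equation}\label{eq:universal}
\alpha\sum_{j=0}^{m-1}s_j\leq n\,m\,s_m,\qquad m=1,2,3,\ldots.
\end{equation}
If $\alpha>n$, then the inequality is reversed.
\end{theorem}

This is a relative of the universal inequalities of Payne, P\'olya and Weinberger \cite{PPW}, and of the bounds of Hersch, Payne and Schiffer \cite{HPS} for Steklov eigenvalues. The idea of turning a universal inequality into a monotone quantity, whose limit is then read off from Weyl's law, is due to Harrell and Stubbe \cite{HS} and Stubbe \cite{Stubbe}. Multiplication by the coordinate functions is the standard source of trial functions in this subject, and Frank and Lieb \cite{FL} used it to prove sharp Sobolev inequalities. The commutator identities of \cite{HS,Stubbe} control Riesz means of order two, whereas we need order one. The new step is to diagonalize one indefinite form in two different Hilbert spaces, $A^2_\alpha$ and $A^2_{\alpha+1}$, and to compare the results.

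For $n\geq2$ we do not claim that \eqref{eq:ball} is optimal for a fixed $N$. For the connection between $N=1$ and isoperimetry in complex hyperbolic space, see \cite{LiSu,Kalaj}.

\begin{problem}
Let $n\geq2$ and $N=\binom{k+n}{n}$. Do the polynomials of degree at most $k$ give the extreme value of $\|\rho\|_{L^{n/\alpha}}$ among orthonormal systems of $N$ functions?
\end{problem}

\subsection*{Organization}
Section~\ref{sec:prelim} sets up the relevant quadratic forms and contains the one-sided Weyl law that we need. Theorem~\ref{thm:universal} is proved in Section~\ref{sec:universal}. In Section~\ref{sec:HL} we deduce Theorems~\ref{thm:ball} and~\ref{thm:main} and the two corollaries. Section~\ref{sec:end} treats the Dirichlet space.

\section{Preliminaries}\label{sec:prelim}
We work in the unit ball of $\mathbb{C}^n$ with $n\geq1$, and refer to \cite{Rudin} for the basic facts on Hardy spaces. Fix $\alpha>0$ with $\alpha\neq n$ and put
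\[a\coloneqq\frac{\alpha}{n},\qquad r\coloneqq\frac{1}{1-a},\qquad\varepsilon\coloneqq\sgn(n-\alpha).\]
Thus $r>1$ if $\varepsilon=1$ and $r<0$ if $\varepsilon=-1$. In both cases $x\mapsto x^r$ is convex on $(0,\infty)$, and we write $\|V\|_{L^r}=(\int V^r\,d\sigma)^{1/r}$.

The monomials are orthogonal in $A^2_\alpha$, with $\|z^\nu\|_\alpha^2=\nu!/(\alpha)_{|\nu|}$, where $(\alpha)_k=\Gamma(\alpha+k)/\Gamma(\alpha)$. Let $\mathcal{H}_k$ be the space of homogeneous polynomials of degree $k$, which has dimension $c_n(k)$. Expanding the reproducing kernel shows that an orthonormal basis $(e)$ of $\mathcal{H}_k$ in $A^2_\alpha$ satisfies
\begin{equation}\label{eq:addition}
\sum_e|e(\zeta)|^2=c_\alpha(k),\qquad\zeta\in\Sp.
\end{equation}
This holds for $\alpha=n$ as well. For $f$ in $\mathcal{H}_k$ we have $\|f\|_{H^2}^2=\Lambda_k\|f\|_\alpha^2$, where $\Lambda_k\coloneqq(\alpha)_k/(n)_k$. The sequence $\Lambda_k^r$ is decreasing, and
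\begin{equation}\label{eq:omega}
\Lambda_k^r\sim\omega k^{-n},\qquad\omega\coloneqq\left(\frac{\Gamma(n)}{\Gamma(\alpha)}\right)^r.
\end{equation}

Let $J$ be the inclusion of $A^2_\alpha$ in $A^2_{\alpha+1}$, which is compact. Let $S_i$ be multiplication by $z_i$ on $A^2_{\alpha+1}$.

\begin{lemma}\label{lem:identities}
For $f$ in $A^2_\alpha$ and $g$ in $A^2_{\alpha+1}$, we have
\begin{align}
\sum_{i=1}^n\|z_if\|_\alpha^2&=\|f\|_\alpha^2+\frac{n-\alpha}{\alpha}\|f\|_{\alpha+1}^2,\label{eq:id1}\\
\|g\|_{\alpha+1}^2&=\|J^*g\|_\alpha^2+\sum_{i=1}^n\|S_i^*g\|_{\alpha+1}^2.\label{eq:id2}
\end{align}
\end{lemma}

\begin{proof}
It suffices to check \eqref{eq:id1} for a monomial of degree $k$. After division by $\|f\|_\alpha^2$, it reads
\[\frac{k+n}{k+\alpha}=1+\frac{n-\alpha}{\alpha}\cdot\frac{\alpha}{k+\alpha}.\]
Let $K_\alpha$ be the reproducing kernel of $A^2_\alpha$. The operator $J^*$ maps $K_{\alpha+1}(\cdot,w)$ to $K_\alpha(\cdot,w)$, and $S_i^*$ multiplies it by $\overline{w_i}$. Hence the identity $K_{\alpha+1}=K_\alpha+\langle z,w\rangle K_{\alpha+1}$ gives $I=JJ^*+\sum_iS_iS_i^*$, which is \eqref{eq:id2}.
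\end{proof}

The study of equality will require unbounded weights, so we isolate the properties that are used. Let $\Q$ be an infinite-dimensional subspace of $A^2_\alpha$ that is invariant under multiplication by $z_1,\ldots,z_n$. A positive definite Hermitian form $\vv$ on $\Q$ will be called \emph{spherical} if
\begin{equation}\label{eq:spherical}
\sum_{i=1}^n\vv(z_if)=\vv(f),\qquad f\in\Q,
\end{equation}
and if the following compactness condition holds.
\begin{itemize}
\item When $\alpha<n$: the space $\Q$ is all of $A^2_\alpha$, and $\vv$ is a compact form.
\item When $\alpha>n$: the norm $\vv^{1/2}$ makes $\Q$ a Hilbert space, whose inclusion in $A^2_\alpha$ is compact.
\end{itemize}
If $V$ is bounded above and below by positive constants, then
\[\vv_V(f)\coloneqq\int_\Sp V|f|^2\,d\sigma\]
is spherical, with $\Q=H^2$ when $\alpha>n$. This follows from $|\zeta|=1$ and \eqref{eq:omega}.

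By the spectral theorem, a spherical form can be written as
\[\vv(f)=\sum_{j\geq0}s_j|\langle f,u_j\rangle_\alpha|^2,\]
where the $u_j$ are orthonormal in $A^2_\alpha$ and span a dense subspace of $\Q$. The $s_j$ are positive, and we order them so that $\varepsilon s_j$ is nonincreasing. Put $\Sigma_m\coloneqq s_0+\cdots+s_{m-1}$. Ky Fan's principle states that if $f_0,\ldots,f_{N-1}$ lie in $\Q$ and are orthonormal in $A^2_\alpha$, then
\begin{equation}\label{eq:KF}
\varepsilon\sum_{j<N}\vv(f_j)\leq\varepsilon\Sigma_N.
\end{equation}
If $s_{N-1}\neq s_N$, then equality forces the $f_j$ to span the same space as $u_0,\ldots,u_{N-1}$.

\begin{lemma}\label{lem:diag}
Let $\vv$ be spherical, let $s>0$, and set
\[\qq(f)\coloneqq\varepsilon\big(\vv(f)-s\|f\|_\alpha^2\big).\]
There are functions $g_0,g_1,\ldots$ in $\Q$, orthonormal in $A^2_{\alpha+1}$, and numbers $\kappa_0\geq\kappa_1\geq\cdots$ tending to $-\infty$, such that
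\[f=\sum_{k\geq0}\langle f,g_k\rangle_{\alpha+1}\,g_k\qquad\text{and}\qquad\qq(f)=\sum_{k\geq0}\kappa_k|\langle f,g_k\rangle_{\alpha+1}|^2\]
for every $f$ in $\Q$. The sequences $(\kappa_k)$ and $(\varepsilon(s_j-s))$ have the same number of positive terms and the same number of zero terms.
\end{lemma}

\begin{proof}
Let $\|f\|_\Q^2$ be $s\|f\|_\alpha^2$ if $\alpha<n$ and $\vv(f)$ if $\alpha>n$. Then $\qq(f)=\mathfrak{k}(f)-\|f\|_\Q^2$, where $\mathfrak{k}$ is a nonnegative compact form on $\Q$. There is a constant $C$ such that
\[\mathfrak{k}(f)\leq\tfrac12\|f\|_\Q^2+C\|f\|_{\alpha+1}^2.\]
Otherwise there would be unit vectors in $\Q$ with $\mathfrak{k}>1/2$ that tend to $0$ in $A^2_{\alpha+1}$. They would tend to $0$ weakly in $\Q$, contradicting the compactness of $\mathfrak{k}$.

It follows that $C\|f\|_{\alpha+1}^2-\qq(f)$ is the square of an equivalent Hilbert norm on $\Q$. Relative to this norm, the form $\|f\|_{\alpha+1}^2$ is compact and positive definite. Its eigenvectors, normalized in $A^2_{\alpha+1}$, are the required $g_k$.

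In either diagonalization of $\qq$, the number of positive coefficients is the largest dimension of a subspace on which $\qq$ is positive definite. The number of zero coefficients is the dimension of the radical of $\qq$.
\end{proof}

The last preliminary result is a weak form of Weyl's law. Such asymptotics are well known, but a direct proof of the part we need is short.

\begin{lemma}\label{lem:weyl}
Let $V$ be a polynomial in $\zeta$ and $\overline{\zeta}$ that is strictly positive on $\Sp$. The eigenvalues of $\vv_V$ satisfy
\[\liminf_{m\to\infty}m\,s_m^r\leq\frac{\omega}{n!}\int_\Sp V^r\,d\sigma.\]
\end{lemma}

\begin{proof}
Put $R(f)=(\vv_V(f)/\|f\|_\alpha^2)^r$. For a closed subspace $\M$ of $\Q$, let $t_0(\M)\geq t_1(\M)\geq\cdots$ be the $r$th powers of the eigenvalues of $\vv_V$ restricted to $\M$. For either sign of $r$, the number $t_m(\M)$ is the minimum of $\sup R$ over the subspaces of $\M$ of codimension $m$. In particular, $s_{M+m}^r\leq t_m(\M)$ if $\M$ has codimension $M$.

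Let $d$ be the degree of $V$. By invariance of $\sigma$ under $\zeta\mapsto e^{i\theta}\zeta$, the spaces $\mathcal{H}_l$ and $\mathcal{H}_{l'}$ are orthogonal for $\vv_V$ when $|l-l'|>d$. Fix $\eta>1$ and a positive integer $L$. For large $k$, put $k_i=\lfloor\eta^ik\rfloor$ and
\[\M_i\coloneqq\bigoplus_{k_i+d\leq l<k_{i+1}}\mathcal{H}_l,\qquad0\leq i<L.\]
Let $\M_L$ consist of the functions in $\Q$ whose homogeneous terms of degree less than $k_L+d$ vanish. The sum $\M=\M_0\oplus\cdots\oplus\M_L$ is orthogonal both for $\vv_V$ and in $A^2_\alpha$. Its codimension is $M=k^n/n!+O(k^{n-1})$.

Since $\Lambda_l^r$ is decreasing, we have
\[R(f)\leq\Lambda_{k_i}^r\left(\frac{\vv_V(f)}{\|f\|_{H^2}^2}\right)^r,\qquad f\in\M_i.\]
For $i=L$ this gives $t_m(\M_L)\leq\Lambda_{k_L}^r\max V^r$. For $i<L$, choose a basis $(e)$ of $\M_i$ that is orthonormal in $H^2$ and diagonalizes $\vv_V$. The min-max principle, Jensen's inequality and \eqref{eq:addition} for $H^2$ give
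\[\sum_mt_m(\M_i)\leq\Lambda_{k_i}^r\sum_e\Big(\int_\Sp V|e|^2\,d\sigma\Big)^r\leq\Lambda_{k_i}^r\dim\M_i\int_\Sp V^r\,d\sigma.\]
With $M'=\lfloor\eta^{nL}M\rfloor$, we conclude that
\[\sum_{M\leq m<M'}s_m^r\leq\sum_{i<L}\Lambda_{k_i}^r\dim\M_i\int_\Sp V^r\,d\sigma+M'\Lambda_{k_L}^r\max V^r.\]
As $k\to\infty$, it follows from \eqref{eq:omega} that $\Lambda_{k_i}^r\dim\M_i\to\omega(\eta^n-1)/n!$ and $M'\Lambda_{k_L}^r\to\omega/n!$. If $\tau$ denotes the lower limit in the lemma, we obtain
\[\tau\,nL\log\eta\leq\frac{\omega}{n!}\left(L(\eta^n-1)\int_\Sp V^r\,d\sigma+\max V^r\right).\]
Divide by $nL\log\eta$, let $L\to\infty$, and then let $\eta\to1$.
\end{proof}

\section{A universal inequality for eigenvalues}\label{sec:universal}
The next lemma is the heart of the paper. Its second assertion is needed only for the cases of equality.

\begin{lemma}\label{lem:key}
Let $\vv$ be spherical and $s>0$. If $m$ is the number of indices $j$ with $\varepsilon(s_j-s)>0$, then
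\begin{equation}\label{eq:key}
\sum_{j<m}\varepsilon(s_j-s)\leq\frac{|n-\alpha|}{\alpha}\,s\,m.
\end{equation}
Suppose that equality holds. With the notation of Lemma~\ref{lem:diag}, put
\[X=\spn\{u_j:j<m\},\quad Y=\spn\{g_k:k<m\},\quad Z=\spn\{g_k:\kappa_k\geq0\}.\]
Then $J^*Y\subset X$, and for every $i$ we have $S_i^*Y\subset Y$ and $z_iY\subset Z$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:diag}, we have $\kappa_k>0$ exactly when $k<m$. Consider the finite family $\mathcal{F}$ in $\Q$ consisting of the functions
\[u_j\quad(j<m)\qquad\text{and}\qquad z_ig_j\quad(1\leq i\leq n,\ j<m).\]
We compute $\sum_{\phi\in\mathcal{F}}\qq(\phi)$ in two ways.

First, \eqref{eq:spherical} and \eqref{eq:id1} show that
\[\sum_{i=1}^n\qq(z_ig_j)=\qq(g_j)-\frac{|n-\alpha|}{\alpha}\,s\,\|g_j\|_{\alpha+1}^2=\kappa_j-\frac{|n-\alpha|}{\alpha}\,s.\]
Since $\qq(u_j)=\varepsilon(s_j-s)$, we get
\begin{equation}\label{eq:first}
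\sum_{\phi\in\mathcal{F}}\qq(\phi)=\sum_{j<m}\varepsilon(s_j-s)+\sum_{j<m}\kappa_j-\frac{|n-\alpha|}{\alpha}\,s\,m.
\end{equation}

Second, Lemma~\ref{lem:diag} gives $\sum_{\phi\in\mathcal{F}}\qq(\phi)=\sum_k\kappa_kb_k$, where
\[b_k\coloneqq\sum_{\phi\in\mathcal{F}}|\langle\phi,g_k\rangle_{\alpha+1}|^2=\sum_{j<m}|\langle u_j,J^*g_k\rangle_\alpha|^2+\sum_{i=1}^n\sum_{j<m}|\langle g_j,S_i^*g_k\rangle_{\alpha+1}|^2.\]
We apply Bessel's inequality to the $u_j$ in $A^2_\alpha$ and to the $g_j$ in $A^2_{\alpha+1}$. By \eqref{eq:id2}, the result is
\begin{equation}\label{eq:bessel}
0\leq b_k\leq\|J^*g_k\|_\alpha^2+\sum_{i=1}^n\|S_i^*g_k\|_{\alpha+1}^2=1.
\end{equation}
Therefore
\begin{equation}\label{eq:second}
\sum_{\phi\in\mathcal{F}}\qq(\phi)\leq\sum_{k<m}\kappa_k,
\end{equation}
and \eqref{eq:key} follows from \eqref{eq:first} and \eqref{eq:second}.

If equality holds in \eqref{eq:key}, then it holds in \eqref{eq:second}. This means that $b_k=1$ for $k<m$ and that $b_k=0$ whenever $\kappa_k<0$. The first condition is equality in the Bessel inequalities behind \eqref{eq:bessel}, so $J^*g_k$ is in $X$ and $S_i^*g_k$ is in $Y$ for $k<m$. The second condition says that $\mathcal{F}$ is contained in $Z$.
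\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:universal}]
The argument applies to any spherical form. Take $s=s_m$ in Lemma~\ref{lem:key}. The number $m'$ of indices with $\varepsilon(s_j-s)>0$ is at most $m$, and $s_j=s$ for $m'\leq j<m$. Hence
\begin{equation}\label{eq:mprime}
\varepsilon(\Sigma_m-ms_m)\leq\frac{|n-\alpha|}{\alpha}\,s_m\,m'\leq\varepsilon\,\frac{n-\alpha}{\alpha}\,m\,s_m.
\end{equation}
This rearranges to $\varepsilon(nms_m-\alpha\Sigma_m)\geq0$.
\end{proof}

To rewrite this as a monotonicity statement, set
\[\gamma_m\coloneqq\sum_{j<m}c_a(j)=\frac{\Gamma(m+a)}{\Gamma(1+a)\Gamma(m)}.\]
Note that $c_a(m)=a\gamma_m/m$ and $\gamma_{m+1}=(1+a/m)\gamma_m$.

\begin{lemma}\label{lem:monotone}
For a spherical form, the sequence $\varepsilon\Sigma_m/\gamma_m$ is nondecreasing. Moreover,
\[s_m^r\geq\left(\frac{\Sigma_N}{\gamma_N}\right)^rc_a(m)^r,\qquad m\geq N\geq1.\]
\end{lemma}

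\begin{proof}
We have just shown that $\varepsilon s_m\geq\varepsilon a\Sigma_m/m$. Adding $\varepsilon\Sigma_m$ and dividing by $\gamma_{m+1}$ gives the first assertion. For $m\geq N$ it follows that
\[\varepsilon s_m\geq\varepsilon\,\frac{\Sigma_m}{\gamma_m}\,c_a(m)\geq\varepsilon\,\frac{\Sigma_N}{\gamma_N}\,c_a(m).\]
This is the second assertion, because $r$ has the sign $\varepsilon$.
\end{proof}

\section{Hardy--Littlewood inequalities for orthonormal systems}\label{sec:HL}
We proceed in three steps.
\begin{itemize}
\item[\textbf{1.}] Compare Lemma~\ref{lem:monotone} with Lemma~\ref{lem:weyl} to estimate $\Sigma_N$ for polynomial weights. This is Lemma~\ref{lem:weights}.
\item[\textbf{2.}] Choose the weight in terms of $\rho$. This gives Theorem~\ref{thm:ball} and the inequalities in Theorem~\ref{thm:main}.
\item[\textbf{3.}] Show that an extremal system produces equality in Lemma~\ref{lem:key}, and identify the resulting invariant subspace of $S^*$.
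\end{itemize}

Put $B\coloneqq(n!)^a\,\Gamma(1+a)/\Gamma(1+\alpha)$. The right-hand side of \eqref{eq:ball} is then $B\gamma_N$, and $B=1$ when $n=1$.

\begin{lemma}\label{lem:weights}
If $V$ is as in Lemma~\ref{lem:weyl}, then $\varepsilon\Sigma_N\leq\varepsilon B\gamma_N\|V\|_{L^r}$ for every $N\geq1$.
\end{lemma}

\begin{proof}
Since $c_a(m)\sim m^{a-1}/\Gamma(a)$, we have $m\,c_a(m)^r\to\Gamma(a)^{-r}$. Lemmas~\ref{lem:monotone} and~\ref{lem:weyl} therefore give
\[\left(\frac{\Sigma_N}{\gamma_N}\right)^r\leq\frac{\omega\,\Gamma(a)^r}{n!}\int_\Sp V^r\,d\sigma=\left(\frac{\Gamma(a)\Gamma(n)(n!)^{a-1}}{\Gamma(\alpha)}\right)^r\int_\Sp V^r\,d\sigma.\]
The last expression in parentheses equals $B$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ball}]
Assume first that the $f_j$ are analytic in a neighborhood of the closed ball. By \eqref{eq:KF} and Lemma~\ref{lem:weights},
\[\varepsilon\int_\Sp V\rho\,d\sigma\leq\varepsilon B\gamma_N\|V\|_{L^r}\]
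for every strictly positive polynomial $V$. By the Stone--Weierstrass theorem, the same holds for every strictly positive continuous $V$. Take $V=(\rho+\delta)^{1/a-1}$, so that $V^r=(\rho+\delta)^{1/a}$, and let $\delta\to0$. We find that
\[\varepsilon\int_\Sp\rho^{1/a}\,d\sigma\leq\varepsilon B\gamma_N\Big(\int_\Sp\rho^{1/a}\,d\sigma\Big)^{1-a},\]
that is, $\varepsilon\|\rho\|_{L^{1/a}}\leq\varepsilon B\gamma_N$.

For a general system, we apply the Gram--Schmidt process to the dilations $f_j(tz)$ and let $t\to1^-$. The Gram matrix of the dilations tends to the identity, so the resulting orthonormal systems converge to $(f_j)$ in $A^2_\alpha$. If $\alpha<n$, they also converge in $H^2$. A subsequence then converges almost everywhere on $\Sp$, and Fatou's lemma applies. If $\alpha>n$, they converge in $H^{2/a}$, and so the quantities $\|\rho\|_{L^{1/a}}$ converge. This proves \eqref{eq:ball} and its reverse.

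The function $x\mapsto\log\Gamma(N+x)-\log\Gamma(N)-x\log N$ is convex and vanishes at $0$ and $1$. Hence $\varepsilon\Gamma(N+a)/\Gamma(N)\leq\varepsilon N^a$, which gives \eqref{eq:LT} and its reverse.

Finally, take an orthonormal basis of the polynomials of degree less than $k$. By \eqref{eq:addition}, as $k\to\infty$,
\begin{equation}\label{eq:shells}
N=c_{n+1}(k-1)\sim\frac{k^n}{n!}\qquad\text{and}\qquad\rho\equiv c_{\alpha+1}(k-1)\sim\frac{k^\alpha}{\Gamma(\alpha+1)}.
\end{equation}
Thus the ratio of the two sides of \eqref{eq:LT} tends to $1$.
\end{proof}

\begin{proof}[Proof of the inequalities in Theorem~\ref{thm:main}]
Now $n=1$ and $a=\alpha$. Put $\rho_m=\sum_{j<m}|f_j|^2$ and $\lambda_N=0$. Theorem~\ref{thm:ball} states that $\varepsilon\|\rho_m\|_{L^{1/\alpha}}\leq\varepsilon\gamma_m$. Summation by parts gives
\[\sum_{j<N}\lambda_j|f_j|^2=\sum_{m=1}^N(\lambda_{m-1}-\lambda_m)\rho_m,\qquad\sum_{j<N}\lambda_jc_\alpha(j)=\sum_{m=1}^N(\lambda_{m-1}-\lambda_m)\gamma_m.\]
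It remains to use Minkowski's inequality if $\alpha<1$, and its reverse for nonnegative functions if $\alpha>1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:spectral}]
H\"older's inequality and \eqref{eq:ball} with $N=1$ give $\|T_V\|\leq B\|V\|_{L^r}$. Since $T_V$ is compact for bounded $V$, it is compact for every $V$ in $L^r$. Applying H\"older's inequality and Theorem~\ref{thm:ball} to the first $N$ eigenfunctions, we get
\[\sum_{j<N}s_j\leq B\gamma_N\|V\|_{L^r}\leq CN^a\|V\|_{L^r},\qquad C\coloneqq\frac{(n!)^a}{\Gamma(\alpha+1)}.\]
For $n=1$, the first inequality says that these partial sums are at most those of $\|V\|_{L^r}T_1$. The assertion about unitarily invariant norms is then Ky Fan's dominance theorem. For any $n$, we obtain
\[\sum_j(s_j-1)_+\leq\sup_{x>0}\big(Cx^a\|V\|_{L^r}-x\big)=(1-a)(a^aC)^r\|V\|_{L^r}^r.\]
To see that the constant is optimal, take $N$ as in \eqref{eq:shells} and $V\equiv N^{1-a}/(aC)$. The right-hand side equals $(1-a)N/a$. By \eqref{eq:shells}, the sum $\sum_{j<N}(s_j-1)$ is asymptotic to the same quantity.
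\end{proof}

From now on $n=1$, and we write $S$ for $S_1$. For $w$ in $\D$, let $E_\beta(w,l)$ be the span of the elements of $A^2_\beta$ that represent the functionals $f\mapsto f^{(j)}(w)$ with $j<l$. These elements are multiples of $z^j(1-\overline{w}z)^{-\beta-j}$, so
\[E_\beta(w,l)=(1-\overline{w}z)^{1-l-\beta}\,\mathcal{P}_l.\]

\begin{lemma}\label{lem:invariant}
Let $Y$ be a subspace of $A^2_{\alpha+1}$ of dimension $N\geq1$. If $S^*Y\subset Y$ and $\dim(Y+zY)\leq N+1$, then $Y=E_{\alpha+1}(w,N)$ for some $w$ in $\D$.
\end{lemma}

\begin{proof}
If $S^*g=\overline{w}g$, then $\langle z^k,g\rangle_{\alpha+1}=w^k\langle1,g\rangle_{\alpha+1}$. Hence $g$ is a multiple of $\sum_kc_{\alpha+1}(k)\overline{w}^kz^k$, which has finite norm only if $|w|<1$. It follows that the kernel of $(S^*-\overline{w})^l$ is trivial for $|w|\geq1$ and has dimension at most $l$ for $|w|<1$. In the latter case it contains $E_{\alpha+1}(w,l)$, and so it equals this space. Decomposing $Y$ into generalized eigenspaces of $S^*$, we get
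\[Y=\bigoplus_{i=1}^pE_{\alpha+1}(w_i,l_i)\]
with distinct points $w_i$ in $\D$ and $l_1+\cdots+l_p=N$.

The explicit formula for $E_\beta$ shows that $E_{\alpha+1}(w,l)+zE_{\alpha+1}(w,l)=E_\alpha(w,l+1)$. By Hermite interpolation, the sum of the spaces $E_\alpha(w_i,l_i+1)$ is direct. Therefore $\dim(Y+zY)=N+p$, and $p=1$.
\end{proof}

\begin{proof}[Proof of the equality statement in Theorem~\ref{thm:main}]
The function $\rho=\sum_j|f_j|^2$ depends only on the span of the $f_j$. The map
\[f(z)\mapsto f\left(\frac{w-z}{1-\overline{w}z}\right)\frac{(1-|w|^2)^{\alpha/2}}{(1-\overline{w}z)^\alpha}\]
is unitary on $A^2_\alpha$ (see \cite[Theorem~1.1]{BKSZ}) and takes $\mathcal{P}_N$ onto $E_\alpha(w,N)$. For this span, $(\rho/\gamma_N)^{1/\alpha}$ is therefore the Poisson kernel at $w$, and equality holds.

Conversely, suppose that $\|\rho\|_{L^{1/\alpha}}=\gamma_N$. Since $\rho>0$ almost everywhere, we may set $V=(\rho/\gamma_N)^{1/\alpha-1}$. Then
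\begin{equation}\label{eq:dual}
\|V\|_{L^r}=1\qquad\text{and}\qquad\int_\T V\rho\,d\sigma=\gamma_N.
\end{equation}
We claim that $\vv_V$ is spherical on a space $\Q$ that contains the $f_j$. For $\alpha<1$, this follows from Corollary~\ref{cor:spectral}.

For $\alpha>1$, note that $\log\rho$ is integrable, because $\rho\geq|f_0|^2$. Let $\psi$ be the outer function with $|\psi|^2=1/V$. It belongs to $H^{2/(\alpha-1)}$. We take $\Q=\psi H^2$, which is contained in $H^{2/\alpha}$ and on which $\vv_V(\psi g)=\|g\|_{H^2}^2$. By \eqref{eq:one} and H\"older's inequality,
\[\|\phi g\|_\alpha\leq\|\phi\|_{H^{2/(\alpha-1)}}\|g\|_{H^2}\]
for all $\phi$ in $H^{2/(\alpha-1)}$. Approximating $\psi$ by polynomials, we see that the inclusion of $\Q$ in $A^2_\alpha$ is compact. Each $f_j/\psi$ is in the Smirnov class and has boundary values in $L^2$ by \eqref{eq:dual}, so $f_j$ is in $\Q$. This proves the claim.

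Apply Theorem~\ref{thm:ball} to the eigenfunctions $u_0,\ldots,u_{m-1}$ of $\vv_V$, and use H\"older's inequality (reversed if $\alpha>1$). This gives $\varepsilon\Sigma_m\leq\varepsilon\gamma_m$ for every $m$. On the other hand, \eqref{eq:KF} and \eqref{eq:dual} give $\varepsilon\Sigma_N\geq\varepsilon\gamma_N$. By Lemma~\ref{lem:monotone}, we conclude that
\[\Sigma_m=\gamma_m\qquad\text{and}\qquad s_m=c_\alpha(m)\qquad\text{for all }m\geq N.\]

In particular, $\alpha\Sigma_N=Ns_N$, so both inequalities in \eqref{eq:mprime} are equalities for $m=N$. The second shows that $m'=N$, which means that $s_{N-1}\neq s_N$. Since equality holds in \eqref{eq:KF}, the $f_j$ span the space $X=\spn\{u_j:j<N\}$. The first shows that equality holds in Lemma~\ref{lem:key} with $s=s_N$. We also have $s_{N+1}\neq s_N$, because $\alpha\neq1$. Thus $s_N$ is a simple eigenvalue, and $\dim Z=N+1$ by Lemma~\ref{lem:diag}.

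Lemma~\ref{lem:key} now gives $S^*Y\subset Y$ and $Y+zY\subset Z$. By Lemma~\ref{lem:invariant}, $Y=E_{\alpha+1}(w,N)$ for some $w$ in $\D$. Hence $X$ contains $J^*Y=E_\alpha(w,N)$, and these two spaces have the same dimension.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:two}]
Apply Theorem~\ref{thm:main} to the system $1,f$. The space $(1-\overline{w}z)^{-1-\alpha}\mathcal{P}_2$ contains the constants only if $w=0$.
\end{proof}

\section{The Dirichlet space}\label{sec:end}
We obtain Theorem~\ref{thm:CM} by transplanting the given functions to $A^2_\alpha$ and adding one more function, close to the constant $1$.

\begin{proof}[Proof of Theorem~\ref{thm:CM}]
For $0<\alpha<1$ and $f(z)=\sum_{k\geq1}a_kz^k$ in $\mathcal{D}_0$, set
\[U_\alpha f(z)\coloneqq\sum_{k\geq1}\sqrt{c_{\alpha+1}(k-1)}\,a_kz^k.\]
Since $c_\alpha(k)=\alpha\,c_{\alpha+1}(k-1)/k$, the map $\sqrt{\alpha}\,U_\alpha$ is an isometry from $\mathcal{D}_0$ into the orthogonal complement of the constants in $A^2_\alpha$. Consequently, the functions
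\[F_0\coloneqq\frac{1+\alpha U_\alpha h}{\sqrt{1+\alpha\|h\|_{\mathcal{D}}^2}}\qquad\text{and}\qquad F_j\coloneqq\sqrt{\alpha}\,U_\alpha f_j\quad(1\leq j\leq N)\]
are orthonormal in $A^2_\alpha$. Theorem~\ref{thm:main} with $\lambda_0=1$ yields
\begin{equation}\label{eq:prelimit}
\int_\T\Big(|F_0|^2+\sum_{j=1}^N\lambda_j|F_j|^2\Big)^{1/\alpha}d\sigma\leq\Big(1+\sum_{j=1}^N\lambda_jc_\alpha(j)\Big)^{1/\alpha}.
\end{equation}
As $\alpha\to0$, we have $c_\alpha(j)/\alpha\to1/j$, so the right-hand side tends to $\exp(\sum_j\lambda_j/j)$.

The numbers $c_{\alpha+1}(k-1)$ lie between $1$ and $k$ and tend to $1$. By dominated convergence, $U_\alpha f\to f$ in $H^2$ for every $f$ in $\mathcal{D}_0$. Along a suitable sequence $\alpha\to0$, we therefore have
\[|F_0|^2+\sum_{j=1}^N\lambda_j|F_j|^2=1+\alpha\Big(2\mre h-\|h\|_{\mathcal{D}}^2+\sum_{j=1}^N\lambda_j|f_j|^2\Big)+o(\alpha)\]
at almost every point of $\T$. Fatou's lemma applied to \eqref{eq:prelimit} gives the inequality. For $h=0$ and $f_j(z)=z^j/\sqrt{j}$, the exponent in the integrand is the constant $\sum_j\lambda_j/j$, so equality holds.
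\end{proof}

\end{document}
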